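# The Maximal-Error Sum Capacity of the Gaussian Vector Multiple-Access Channel Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $K$-user Gaussian multiple-access channel with several receive antennas and deterministic encoders, when every tuple of messages must be decoded reliably. Under average error, the sum capacity of this channel is the value of a log-determinant program. Under maximal error it has been unknown. We prove an upper bound that subtracts from the log-determinant a penalty for overlap between the users' covariance matrices. The proof uses Gaussian concentration to find many pairs of codewords that partly cancel. Together with a coding argument, the bound determines exactly when the two sum capacities agree: the optimal received covariance must split, over long blocks, into asymptotically orthogonal parts, one for each user.

We then apply this criterion to the problem of finding a formula for the maximal-error sum capacity, and show that no computable formula exists. No algorithm approximates this capacity to within any fixed number of bits, even when there are only four users. The same is true when the number of users is arbitrary and each has one antenna.

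## I. Introduction

The multiple-access channel (MAC) is the best understood network in information theory, provided that the probability of error is averaged over the messages [1]. For Gaussian channels with any number of users and antennas, the sum capacity is then the solution of a convex program [2], [3]. For a single user, expurgation shows that the maximal probability of error leads to the same capacity. Expurgation fails with several users, because the message tuples that remain need not form a product set. Dueck [4] gave a discrete MAC whose capacity region does shrink under maximal error.

Little else is known about the maximal-error region. It has been characterized for a class of deterministic channels when list decoding is allowed [5], and the difference between the two criteria disappears if the encoders may randomize [6]. For deterministic encoders the general problem is open; see Kosut [7]. Fong and Tan [8, footnote 1] note that it is open even for the scalar Gaussian MAC. In the scalar case the *sum* capacity at least is known, since time division attains the average-error value. With several receive antennas time division is generally suboptimal, and the sum capacity itself has been unknown.

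In this paper we give a new upper bound on the maximal-error sum capacity of every Gaussian vector MAC. A code with small maximal error stays reliable when the messages are made dependent. We couple two users' messages so that their signals are negatively correlated. This lowers the entropy of the output in proportion to the correlation, but lowers the entropy of the messages only in proportion to its square. The coupling exists unless the two signals lie in nearly orthogonal subspaces, and in that case a simple code loses nothing. We thus obtain a necessary and sufficient condition for the two sum capacities to agree.

Parts of this argument have precedents. Testing a code on a non-product set of messages goes back to Dueck [4]. Austrin, Kaski, Koivisto and Nederlof [9] used an isoperimetric inequality to find correlated codeword pairs in zero-error codes for the binary adder channel. Talagrand's transportation inequality was applied to the outputs of good codes by Polyanskiy and Verdú [10], and to interference channels by Polyanskiy and Wu [11]. Couplings that trade correlation against mutual information are the subject of information-constrained optimal transport; see Bai, Wu and Özgür [12] and Liu [13]. Our coupling lemma is of this type. It applies to two arbitrary codebooks and keeps track of their covariance matrices.

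As an application, we show that the maximal-error sum capacity cannot be computed. Covariance matrices over a long block need not commute. As a result, our condition can express that a graph has an approximate quantum 3-coloring, a property that is undecidable [14], [15] because $\mathrm{MIP}^*=\mathrm{RE}$ [16]. Nonlocal games were brought to the MAC by Leditzky, Alhejji, Levin and Smith [17], who obtained NP-hardness for discrete channels and undecidability for senders who share entanglement. Uncomputable capacities are also known for channels with memory [18] and, very recently, for memoryless Gaussian networks [19]; the latter paper reviews related results for discrete relay and interference channels. Our channel is classical and memoryless, and its average-error sum capacity is known exactly. The difficulty comes entirely from the error criterion.

### A. Organization of the Paper

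Section II defines the channel and Section III recalls the known bounds. Section IV states the new bound and the condition for equality. Section V constructs channels from graphs and deduces uncomputability. The remaining proofs occupy Sections VI–VIII, and Section IX concludes.

## II. Channel Model

There are $K\ge2$ users and $d$ receive antennas. In each channel use,
$$Y=\sum_{k=1}^K H_kX_k+Z,$$
where $H_k$ is a real $d\times d_k$ matrix and $Z\sim\mathcal N(0,I_d)$ is independent across uses. User $k$ has power $P_k>0$. Logarithms are natural.

A code of length $n$ consists of:

1. for each $k$, codewords $x_k(w)\in\mathbb R^{d_k}\otimes\mathbb R^n$, $w\in\{1,\dots,M_k\}$, with $|x_k(w)|^2\le nP_k$;
2. a decoder that maps the output to a tuple of messages.

Its maximal error is the largest, over all message tuples, of the conditional probability of incorrect decoding. A rate tuple $(R_k)$ is achievable if there are codes with $M_k\ge e^{nR_k}$ whose maximal error tends to zero as $n\to\infty$. The supremum of $\sum_kR_k$ over achievable tuples is $C_{\max}$. With average error in place of maximal error, it is $C_{\rm avg}$.

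### A. Covariance Tuples

A fixed matrix such as $H_k$ acts on blocks of length $n$ as $H_k\otimes I_n$, and we omit the second factor. For matrices acting on such blocks, put
$$\tau(A)=\tfrac1n\operatorname{tr}A,\qquad \|A\|_2=\tau(A^TA)^{1/2},\qquad \|A\|_1=\tau\big((A^TA)^{1/2}\big).$$
The operator norm is $\|A\|$ and the unnormalized Frobenius norm is $\|A\|_F$.

A sequence of matrices, whose block lengths may vary, is *bounded* if its operator norms are bounded. For bounded sequences, $A\approx B$ means $\|A-B\|_2\to0$. This relation is preserved by sums, products and transposes, and it implies $\tau(A)-\tau(B)\to0$.

**Definition II.1.** A *covariance tuple* of length $n$ is a tuple $S=(S_1,\dots,S_K)$ with $S_k=H_kQ_kH_k^T$, where $Q_k\succeq0$ acts on $\mathbb R^{d_k}\otimes\mathbb R^n$ and $\tau(Q_k)\le P_k$. With $N=dn$, write
$$\Sigma=I+\sum_kS_k,\qquad T_k=\Sigma^{-1/2}S_k\Sigma^{-1/2}.$$
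The *rate* and *overlap* of $S$ are
$$J(S)=\frac1{2n}\log\det\Sigma,\qquad \omega(S)=\max_{k\ne l}\frac1N\operatorname{tr}(T_kT_l).$$

Since $0\preceq T_k\preceq I$, we have $0\le\omega(S)\le1$.

## III. Existing Bounds

**Proposition III.1 (Average error [2], [3]).** $C_{\rm avg}$ is the maximum of $J(S)$ over covariance tuples of length one. In particular, this maximum is an upper bound on $C_{\max}$.

By strict concavity, all maximizers have the same total $S^*=\sum_kS_k$. Put $\Sigma_*=I+S^*$. The time average of the diagonal blocks of a covariance tuple is a tuple of length one. Hence first-order optimality gives, for tuples of every length,
$$\tau\big(\Sigma_*^{-1}(\Sigma-\Sigma_*)\big)\le0.\tag{1}$$
Since $\log x\le x-1$, it follows that $J(S)\le C_{\rm avg}$ for every length.

The only consequence of maximal error that our converse needs is the following form of Fano's inequality. Here and below, $Y$ and $Z$ denote whole blocks.

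**Proposition III.2.** Let a code have maximal error $\epsilon$, and let $L=\sum_k\log M_k$. Under *every* joint law of the messages $W=(W_1,\dots,W_K)$,
$$H(W)-\epsilon L-\log2\le h(Y)-h(Z).\tag{2}$$

Indeed, the probability of error is at most $\epsilon$ under every law, and $I(W;Y)=h(Y)-h(Z)$. Independent uniform messages in (2) give back $C_{\max}\le C_{\rm avg}$. To do better, one must show that a useful dependent law exists for an arbitrary code.

## IV. New Bounds for the Gaussian Vector MAC

### A. Improving on the Average-Error Bound

Suppose that two users have independent Gaussian signals in a common subspace, and give them a small correlation $-\rho$. The output power drops, so $h(Y)$ decreases by order $\rho n$. The mutual information between the signals is only of order $\rho^2n$. Inequality (2) therefore improves by a constant per channel use.

A codebook is a finite set, and its covariance alone does not guarantee that it can be coupled in this way. However, if the sum rate is close to the log-determinant, then a very noisy observation of one codeword says little about its location. Concentration inequalities then couple that codeword to an exactly Gaussian vector, with the expected cross-covariance. We do this for two users and correlate the two Gaussian vectors.

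### B. Via the Overlap of the Covariances

**Theorem IV.1.** For every Gaussian vector MAC,
$$C_{\max}\le\sup_S\Big[J(S)-2^{-18}\,d\,\omega(S)^6\Big],$$
where the supremum is over covariance tuples of all lengths.

The bound is never weaker than Proposition III.1. We have not optimized the constant or the exponent.

### C. When the Two Sum Capacities Agree

**Definition IV.1.** A *splitting* is a bounded sequence of covariance tuples such that
$$\sum_kS_k\approx S^*,\qquad S_kS_l\approx0\quad\text{for all }k\ne l.$$

**Theorem IV.2.** $C_{\max}=C_{\rm avg}$ if and only if the channel has a splitting.

When $d=1$, time division is a splitting. In general the $Q_k$ in a splitting need not be diagonal in any common basis of the time axis. The next section exploits this freedom.

## V. Channels Built from Graphs

**Definition V.1.** A finite graph $G$ is *approximately 3-colorable* if there is a sequence of families of complex $n\times n$ orthogonal projections $\Pi_{v,c}$, indexed by vertices $v$ and colors $c\in\{1,2,3\}$, such that $\sum_c\Pi_{v,c}=I$ for every $v$ and
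$$\tau(\Pi_{u,c}\Pi_{v,c})\to0\quad\text{for every edge }uv\text{ and every }c.$$

In the language of [14], the noncommutative Max-3-Cut of $G$ equals its number of edges. For $n=1$ this is ordinary 3-colorability.

Given a nonempty $G$, let $F$ be its Cartesian product with a triangle. The vertices of $F$ are the pairs $(v,c)$. Two pairs are adjacent if they have the same $v$ and different colors, or the same color and adjacent vertices. Let $F$ have $m$ vertices, numbered $1,\dots,m$, and $r$ edges. Let $\Gamma$ be its adjacency matrix.

### A. The Four-User Channel

Let $\Phi$ be the $(r+m)\times m$ matrix formed by placing the edge–vertex incidence matrix of $F$ above $\operatorname{diag}(m,2m,\dots,m^2)$. Then
$$\Phi^T\Phi=\Delta+\Gamma,\qquad \Delta=\operatorname{diag}(\Delta_i),\quad \Delta_i=\deg(i)+m^2i^2.$$
The numbers $\Delta_i$ are distinct. Take $d=(r+m)+m$ receive antennas, in two groups of these sizes, and put
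$$\Psi_1=\begin{pmatrix}\Phi\\ I_m\end{pmatrix},\qquad \Psi_2=\begin{pmatrix}\Phi\\ -\Delta\end{pmatrix}.$$
Let $H_1,H_2$ be the orthogonal projections onto the column spaces of $\Psi_1,\Psi_2$. Let $H_3,H_4$ be the orthogonal projections onto the first and second antenna groups. The powers are
$$P_1=P_2=\frac m3,\qquad P_3=r+\frac{2m}3,\qquad P_4=\frac{2m}3.$$
Encoding an operator in the relative position of four subspaces is a classical device [20].

### B. The Channel with Single-Antenna Users

Take $d=r$ receive antennas, one for each edge $f$ of $F$, with coordinate vectors $e_f$. For each vertex $i$, choose an orthogonal basis of $\operatorname{span}\{e_f:f\ni i\}$ consisting of integer vectors and containing $u_i=\sum_{f\ni i}e_f$. Create one user for each vector of each of these bases, and one further user for each $e_f$. The user with vector $h$ has channel matrix $h$ and power $1/(3|h|^2)$.

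Both channels have rational parameters that can be computed from $G$.

**Theorem V.1.** For each of the two channels, $C_{\rm avg}=\frac d2\log2$. Moreover, $C_{\max}=C_{\rm avg}$ if and only if $G$ is approximately 3-colorable.

For example, a triangle gives equality. The complete graph on four vertices gives $C_{\max}<C_{\rm avg}$, because the twelve projections have total normalized trace $4$, while each color can account for at most $1+o(1)$.

### C. The Problem of Computing $C_{\max}$

We use the following consequence of $\mathrm{MIP}^*=\mathrm{RE}$ [16].

**Proposition V.1 (Harris [14]; Culf and Mastel [15]).** There is an algorithm that maps each Turing machine to a finite graph, such that the graph is approximately 3-colorable if and only if the machine halts on the empty input.

**Theorem V.2.** Consider Gaussian vector MACs with rational matrices and powers, restricted either to $K=4$ or to single-antenna users. For each of these two classes, no algorithm can do any of the following for every channel in the class:

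1. decide whether $C_{\max}=C_{\rm avg}$;
2. output a sequence of rational upper bounds converging to $C_{\max}$;
3. output a rational number within $a$ of $C_{\max}$, for a fixed $a>0$.

*Proof.* Given a machine, construct its graph and the corresponding channel. By Theorem V.1, $C_{\max}=\frac d2\log2$ if the machine halts, and $C_{\max}<\frac d2\log2$ otherwise. This proves 1).

Given an algorithm as in 2), run the machine while searching for an upper bound below $\frac d2\log2$. Exactly one of the two processes terminates, so we could decide halting.

For 3), we find for each $j$ a channel in the same class with sum capacity $jC_{\max}$. If $q_j$ is within $a$ of that value, and $a$ is rounded up to a rational, then $(q_j+a)/j$ is a sequence as in 2).

For four users, take the matrices $H_k\otimes I_j$ and the powers $jP_k$. Codes of length $n$ for this channel are exactly the codes of length $nj$ for the original one.

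For single-antenna users, take $j$ copies of the channel with disjoint users and antennas. Product codes achieve $jC_{\max}$. Conversely, fixing the messages in all other copies leaves a code for one copy with a randomized decoder. Choosing that decoder's most likely output at most doubles the maximal error. Thus each copy contributes at most $C_{\max}$. ∎

In particular, $C_{\max}$ has no single-letter or finite-letter formula that can be evaluated to a prescribed accuracy. Every computable outer bound is loose on some four-user channel.

## VI. Proof of Theorem IV.1

Fix a code of length $n$ and maximal error $\epsilon$. Let the messages be independent and uniform, and let $Q_k$ be the covariance of $x_k(W_k)$. This defines a covariance tuple $S$. Put
$$V_k=\Sigma^{-1/2}H_k\big(x_k(W_k)-\mathbb E\,x_k(W_k)\big),\qquad \tilde Y=\sum_kV_k+\Sigma^{-1/2}Z.$$
Then $V_k$ has covariance $T_k$ and $\tilde Y$ has covariance $I$. Define the deficit $\eta$ by
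$$(1-\epsilon)L-\log2=\tfrac12\log\det\Sigma-\eta N.\tag{3}$$

Since $h(\tilde Y)=h(Y)-\frac12\log\det\Sigma$, inequality (2) says that under every law of the messages
$$h(\tilde Y)\ge\tfrac N2\log(2\pi e)-\eta N-\big(L-H(W)\big).\tag{4}$$
The independent uniform law shows that $\eta\ge0$. We will prove that $\eta\ge2^{-18}\omega(S)^6$. The theorem then follows by dividing (3) by $n$ and letting $n\to\infty$.

We need two lemmas, whose proofs are given afterwards. For $s>0$, let $U_k=\sqrt s\,V_k+Z_k'$, where $Z'_k\sim\mathcal N(0,I_N)$ is independent of everything else.

**Lemma VI.1.** For every $k$, $\ \mathbb E\big|\mathbb E[V_k\mid U_k]\big|^2\le(s+2\eta)N$.

**Lemma VI.2.** Let $k\ne l$ and $\kappa>0$, and suppose that $\mathbb E|\mathbb E[V_j\mid U_j]|^2\le\kappa^2N$ for $j=k,l$. For each $0<\rho\le\frac12$ there is a coupling of $W_k$ and $W_l$, with uniform marginals, such that $I(W_k;W_l)\le\rho^2N$ and
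$$\mathbb E\langle V_k,V_l\rangle\le-\rho s\big[\operatorname{tr}(T_kT_l)-(2\kappa+\kappa^2)N\big]+\rho^2N.$$

Choose $k,l$ attaining $\omega=\omega(S)$. We may assume that $\omega>0$ and $\eta\le\omega^2/144$, since otherwise the claim is immediate. Take $s=\omega^2/72$. By Lemma VI.1, Lemma VI.2 applies with $\kappa=\omega/6$, and then $2\kappa+\kappa^2\le\omega/2$.

Use the resulting coupling for $(W_k,W_l)$, and keep the other messages independent and uniform. Now
$$L-H(W)=I(W_k;W_l),\qquad \mathbb E|\tilde Y|^2=N+2\,\mathbb E\langle V_k,V_l\rangle.$$
The Gaussian entropy bound and $\log(1+x)\le x$ give
$$h(\tilde Y)\le\tfrac N2\log(2\pi e)+\mathbb E\langle V_k,V_l\rangle.$$
Comparing with (4) and using Lemma VI.2, we obtain
$$\eta\ge\frac{-\mathbb E\langle V_k,V_l\rangle-I(W_k;W_l)}N\ge\frac{\rho s\omega}2-2\rho^2.$$
The choice $\rho=s\omega/8$ yields
$$\eta\ge\frac{s^2\omega^2}{32}=\frac{\omega^6}{165888}\ge2^{-18}\omega^6.\qquad∎$$

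### A. Proof of Lemma VI.1

Here the messages are independent and uniform. Let $D$ be the covariance of $\mathbb E[V_k\mid U_k]=\mathbb E[\tilde Y\mid U_k]$. The average conditional covariance of $\tilde Y$ given $U_k$ is $I-D$. Hence
$$h(\tilde Y\mid U_k)\le\tfrac12\log\det\big(2\pi e(I-D)\big)\le\tfrac N2\log(2\pi e)-\tfrac12\operatorname{tr}D.$$
Data processing and the Gaussian channel bound give
$$h(\tilde Y)-h(\tilde Y\mid U_k)\le I(V_k;U_k)\le\tfrac s2\operatorname{tr}T_k\le\tfrac{sN}2.$$
By (4), $h(\tilde Y)\ge\frac N2\log(2\pi e)-\eta N$. These three inequalities give $\operatorname{tr}D\le(s+2\eta)N$. ∎

### B. Proof of Lemma VI.2

Let $\gamma$ be the standard Gaussian law on $\mathbb R^N$. We use Talagrand's inequality [21] followed by Gross's logarithmic Sobolev inequality [22]. For a law $\nu$ with a smooth positive density relative to $\gamma$, they state that
$$\mathsf W_2^2(\nu,\gamma)\le2D(\nu\|\gamma)\le\int\Big|\nabla\log\frac{d\nu}{d\gamma}\Big|^2d\nu,\tag{5}$$
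where $\mathsf W_2$ is the quadratic Wasserstein distance.

Fix $j\in\{k,l\}$. The law of $U_j$ has relative density
$$u\mapsto\mathbb E\exp\big(\sqrt s\langle V_j,u\rangle-s|V_j|^2/2\big),$$
whose logarithmic gradient is $\sqrt s\,\mathbb E[V_j\mid U_j=u]$. By (5), there is a joint law of $(W_j,U_j,\xi_j)$, extending that of $(W_j,U_j)$, such that
$$\xi_j\sim\gamma,\qquad \mathbb E|\xi_j-U_j|^2\le s\kappa^2N.$$

Let $\Lambda_j=\mathbb E[V_j\xi_j^T]$. Then
$$\Lambda_j-\sqrt s\,T_j=\mathbb E[V_j(\xi_j-U_j)^T].$$
Since $T_j\preceq I$, Cauchy–Schwarz gives $|\mathbb E[V_j\zeta]|^2\le\mathbb E\zeta^2$ for every scalar random variable $\zeta$. Applying this to each column shows that
$$\|\Lambda_j-\sqrt s\,T_j\|_F^2\le s\kappa^2N.$$
Also $\|T_j\|_F^2\le N$. Expanding the product, we get
$$\operatorname{tr}(\Lambda_k\Lambda_l^T)\ge s\big[\operatorname{tr}(T_kT_l)-(2\kappa+\kappa^2)N\big].\tag{6}$$

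Now let $(\xi_k,\xi_l)$ be jointly Gaussian with standard marginals and cross-covariance $-\rho I$. Given this pair, draw $W_k$ and $W_l$ independently, each from its conditional law given its own $\xi_j$. Both messages remain uniform, and
$$I(W_k;W_l)\le I(\xi_k;\xi_l)=-\tfrac N2\log(1-\rho^2)\le\rho^2N.$$

Let $f_j(\xi)=\mathbb E[V_j\mid\xi_j=\xi]$, and let $f_j^{(p)}$ be its Hermite component of degree $p$. We have $f_j^{(0)}=0$, $f_j^{(1)}(\xi)=\Lambda_j\xi$, and $\|f_j\|^2_{L^2(\gamma)}\le N$. Mehler's formula gives
$$\mathbb E\langle V_k,V_l\rangle=\sum_{p\ge1}(-\rho)^p\big\langle f_k^{(p)},f_l^{(p)}\big\rangle_{L^2(\gamma)}\le-\rho\operatorname{tr}(\Lambda_k\Lambda_l^T)+\rho^2N.$$
Substituting (6) completes the proof. ∎

## VII. Proof of Theorem IV.2

### A. Equality Gives a Splitting

Suppose that $C_{\max}=C_{\rm avg}$. Since $J(S)\le C_{\rm avg}$, Theorem IV.1 gives a sequence of tuples with $J(S)\to C_{\rm avg}$ and $\omega(S)\to0$. We turn it into a splitting in three steps.

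*The total covariance converges.* Let $x_1,\dots,x_N$ be the eigenvalues of $\Sigma_*^{-1/2}\Sigma\Sigma_*^{-1/2}$. By (1),
$$0\le\frac1n\sum_i(x_i-1-\log x_i)\le2\big(C_{\rm avg}-J(S)\big)\to0.$$
For each $\delta>0$ there is a constant $c_\delta$ such that $|x-1|\le\delta+c_\delta(x-1-\log x)$ for all $x>0$. Therefore $\frac1n\sum_i|x_i-1|\to0$, and
$$\|\Sigma-\Sigma_*\|_1\to0.\tag{7}$$

*Large eigenvalues can be removed.* Let $b=\|S^*\|$, and obtain $S_k'$ from $S_k$ by replacing each eigenvalue $x$ with $\min(x,b)$. This is again a covariance tuple. To see this, put $B_k=H_kQ_k^{1/2}$ and $g(x)=\min(1,b/x)$, with $g(0)=1$. Then $S'_k=H_kQ_k'H_k^T$, where
$$Q_k'=Q_k^{1/2}g(B_k^TB_k)Q_k^{1/2}\preceq Q_k.$$

We have $S_k-bI\preceq\Sigma-\Sigma_*$, and the trace of the positive part of a matrix is monotone. Thus
$$\|S_k-S_k'\|_1=\tau\big((S_k-bI)_+\big)\le\|\Sigma-\Sigma_*\|_1\to0.$$
The new sequence is bounded and $\|A\|_2^2\le\|A\|\,\|A\|_1$, so $\sum_kS_k'\approx S^*$.

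*The parts are orthogonal.* For $k\ne l$, the inequalities $S_j'\preceq S_j$ give
$$0\le\tau(\Sigma^{-1}S'_k\Sigma^{-1}S'_l)\le d\,\omega(S)\to0.$$
Since $\Sigma,\Sigma_*\succeq I$, we have $\|\Sigma^{-1}-\Sigma_*^{-1}\|_1\le\|\Sigma-\Sigma_*\|_1$. By (7), we may therefore replace $\Sigma$ with $\Sigma_*$ in this trace. It then equals $\|(S_k')^{1/2}\Sigma_*^{-1}(S_l')^{1/2}\|_2^2$, so
$$S_k'\Sigma_*^{-1}S_l'\approx0\qquad(k\ne l).\tag{8}$$

It follows that
$$S_k'-S_k'\Sigma_*^{-1}=S_k'\Sigma_*^{-1}S^*\approx S_k'\Sigma_*^{-1}S_k'.$$
The right side is symmetric, so $S_k'\Sigma_*^{-1}\approx\Sigma_*^{-1}S_k'$. Using (8) again,
$$S_k'S_l'=\Sigma_*(\Sigma_*^{-1}S_k')S_l'\approx\Sigma_*S_k'\Sigma_*^{-1}S_l'\approx0.$$
Hence $S'$ is a splitting.

### B. A Splitting Gives Equality

Fix $0<\theta<1$. Along the splitting, let $\Pi_k$ be the spectral projection of $S_k$ onto $[\theta,\infty)$. Since $\theta\Pi_k\preceq S_k$,
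$$\delta:=\max_{k\ne l}\tau(\Pi_kS_l)\le\theta^{-1}\max_{k\ne l}\tau(S_kS_l)\to0.$$
Also $J(S)\to C_{\rm avg}$. Fix one member of the sequence, of length $n$, for which $J(S)\ge C_{\rm avg}-\theta$ and $4K^3\delta<\theta^2$.

We code over $B$ blocks of length $n$, and the receiver decodes user $k$ from the projections $\Pi_kY$ alone. Put
$$c=\frac{1-\theta}{1+\theta},\qquad r_k=\frac1{2n}\log\det(I+c\,\Pi_kS_k).$$
A user with $r_k\le\theta$ stays silent. Any other user draws $M=\lfloor e^{nB(r_k-\theta)}\rfloor$ codewords with independent $\mathcal N(0,(1-\theta)Q_k)$ blocks.

First ignore the other users. Gallager's random coding bound [23, Chs. 5 and 7], with parameter $\theta$, bounds the expected error of maximum-likelihood decoding by
$$M^\theta e^{-\theta nBr_k}\le e^{-\theta^2nB}.$$
Call a codeword $x$ *good* if:

1. its error probability in the absence of the other users is at most $4e^{-\theta^2nB}$;
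2. $\sum_{l\ne k}|\Pi_lH_kx|^2\le4K\delta nB$;
3. $|x|^2\le nBP_k$.

By Markov's inequality, each of the first two conditions fails with probability at most $1/4$. The third fails with vanishing probability as $B\to\infty$. For large $B$, some codebook therefore has at least $M/3$ good codewords. We keep only these, together with their decoding sets.

Now let all users transmit, and fix any tuple of messages. The interference $v=\sum_{l\ne k}\Pi_kH_lx_l$ at decoder $k$ is a deterministic vector with $|v|^2\le4K^3\delta nB$. For standard Gaussian $Z$ and any measurable set $\mathcal E$, Cauchy–Schwarz gives
$$\Pr(Z+v\in\mathcal E)=\mathbb E\big[\mathbf 1_{\mathcal E}(Z)\,e^{\langle v,Z\rangle-|v|^2/2}\big]\le\Pr(Z\in\mathcal E)^{1/2}e^{|v|^2/2}.$$
The maximal error is thus at most
$$2K\exp\big(-(\theta^2-4K^3\delta)nB/2\big),$$
which tends to zero. Lengths that are not multiples of $n$ are handled by padding with zeros.

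Finally, comparing eigenvalues gives
$$r_k\ge\frac1{2n}\log\det(I+S_k)-\frac d2(\theta-\log c).$$
Since $\prod_k\det(I+S_k)\ge\det(I+\sum_kS_k)$, we obtain
$$C_{\max}\ge C_{\rm avg}-(K+1)\theta-\frac{Kd}2(\theta-\log c).$$
Letting $\theta\to0$ completes the proof. ∎

## VIII. Proof of Theorem V.1

In both channels $\tau(S_k)\le p_k$, where $p_k=P_k$ for the four-user channel and $p_k=1/3$ for the other. In both cases $\sum_kp_k=d$. We will exhibit a tuple of length one with $\sum_kS_k=I$. Concavity of the logarithm then shows that $S^*=I$ and $C_{\rm avg}=\frac d2\log2$. By Theorem IV.2, it will remain to show that a splitting exists exactly when $G$ is approximately 3-colorable.

We use two lemmas, both proved in the Appendix.

**Lemma VIII.1.**

(a) Let a bounded sequence of covariance tuples for either channel satisfy $\sum_kS_k\approx I$. Then $\tau(S_k)\to p_k$. Moreover, $S_kS_l\approx0$ for all $k\ne l$ if and only if $S_k^2\approx S_k$ for all $k$.

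(b) Let $X$ be a bounded sequence of symmetric matrices with $X^2\approx X$ and $\tau(X)=p>0$. Then there is a bounded sequence $X^\sharp\succeq0$ with $X^\sharp\approx X$ and $\tau(X^\sharp)\le p$.

**Lemma VIII.2.**

(a) If $G$ is approximately 3-colorable, there is a sequence of families of real orthogonal projections $A_1,\dots,A_m$ with $\tau(A_i)=1/3$ and $A_iA_j\approx0$ for every edge $ij$ of $F$.

(b) Suppose that bounded sequences of real symmetric matrices $A_1,\dots,A_m$ satisfy $A_i^2\approx A_i$, $\sum_i\tau(A_i)\to m/3$, and $A_iA_j\approx0$ for every edge $ij$ of $F$. Then $G$ is approximately 3-colorable.

Families as in (a) are approximate versions of the projective packings of Mančinska and Roberson [24].

### A. The Four-User Channel

Each $H_k$ is an orthogonal projection. Thus the admissible $S_k$ are exactly the positive semidefinite matrices supported on the range of $H_k$ with $\tau(S_k)\le P_k$. Direct multiplication gives
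$$\Psi_1^T\Psi_1=I+\Delta+\Gamma,\qquad \Psi_2^T\Psi_2=\Delta+\Delta^2+\Gamma,\qquad \Psi_1^T\Psi_2=\Gamma.\tag{9}$$
For a block-diagonal matrix $\mathcal A=A_1\oplus\dots\oplus A_m\succeq0$, which commutes with $\Delta$, define
$$S_1=\Psi_1(I+\Delta)^{-1}\mathcal A\,\Psi_1^T,\qquad S_2=\Psi_2(\Delta+\Delta^2)^{-1}\mathcal A\,\Psi_2^T.\tag{10}$$
With respect to the two antenna groups, the off-diagonal blocks of these matrices cancel, and
$$S_1+S_2=\Theta\oplus\mathcal A,\qquad \Theta=\Phi\,\Delta^{-1}\mathcal A\,\Phi^T.\tag{11}$$
Since $\Gamma$ has zero diagonal, $\tau(S_1)=\tau(S_2)=\tau(\Theta)=\tau(\mathcal A)$.

*The optimal covariance.* Take $n=1$ and $\mathcal A=I/3$. Because $\Gamma\preceq\Delta$,
$$\|\Theta\|=\tfrac13\|\Delta^{-1/2}(\Delta+\Gamma)\Delta^{-1/2}\|\le\tfrac23.$$
Hence $S_3=(I-\Theta)\oplus0$ and $S_4=0\oplus(I-\mathcal A)$ are positive semidefinite. They have traces $P_3$ and $P_4$, and $\sum_kS_k=I$.

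*From a coloring to a splitting.* Take the $A_i$ from Lemma VIII.2(a). Then $\mathcal A^2=\mathcal A$, $\tau(\mathcal A)=m/3$, and $\mathcal A\Gamma\mathcal A\approx0$. By (9) and $\Phi^T\Phi=\Delta+\Gamma$, the matrices in (10) and (11) satisfy
$$S_1^2\approx S_1,\qquad S_2^2\approx S_2,\qquad \Theta^2\approx\Theta.$$
Put $S_3=(I-\Theta)^\sharp\oplus0$ and $S_4=0\oplus(I-\mathcal A)$. All four power constraints hold, $\sum_kS_k\approx I$, and $S_k^2\approx S_k$ for each $k$. By Lemma VIII.1(a), this is a splitting.

*From a splitting to a coloring.* The matrices $\Phi,\Psi_1,\Psi_2$ have left inverses. In any splitting we may therefore write $S_j=\Psi_jD_j\Psi_j^T$ for $j=1,2$, with $D_j$ bounded and symmetric.

The matrices $S_3$ and $S_4$ have no blocks joining the two antenna groups. The off-diagonal block of $\sum_kS_k\approx I$ thus gives
$$\Phi(D_1-D_2\Delta)\approx0.$$
So $D_1\approx D_2\Delta$, and transposing shows that $D_2\Delta\approx\Delta D_2$. The $\Delta_i$ are distinct, so the $n\times n$ blocks of $D_2$ satisfy $(D_2)_{ij}\approx0$ for $i\ne j$.

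Set $A_i=(\Delta_i+\Delta_i^2)(D_2)_{ii}$ and $\mathcal A=\bigoplus_iA_i$. Then
$$D_1\approx(I+\Delta)^{-1}\mathcal A,\qquad D_2\approx(\Delta+\Delta^2)^{-1}\mathcal A.$$
The lower diagonal block of $\sum_kS_k\approx I$ now gives $S_4\approx0\oplus(I-\mathcal A)$. By Lemma VIII.1(a),
$$\mathcal A^2\approx\mathcal A,\qquad \tau(\mathcal A)\to m-P_4=m/3.$$

Finally, (9) gives $S_1S_2=\Psi_1D_1\Gamma D_2\Psi_2^T$. Since $S_1S_2\approx0$, we have $\mathcal A\Gamma\mathcal A\approx0$. That is, $A_iA_j\approx0$ on every edge of $F$. Lemma VIII.2(b) shows that $G$ is approximately 3-colorable.

### B. The Channel with Single-Antenna Users

Write $\hat h=h/|h|$. The admissible received covariances of the user with vector $h$ are
$$\hat h\hat h^T\otimes A,\qquad A\succeq0,\quad \tau(A)\le1/3.$$
The matrices $\hat h\hat h^T$ of the users attached to vertex $i$ sum to $\sum_{f\ni i}e_fe_f^T$. Each edge has two endpoints and one further user. Taking $n=1$ and $A=1/3$ for every user therefore gives $\sum_kS_k=I$.

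Given the projections of Lemma VIII.2(a), assign $A_i$ to every user attached to vertex $i$. Assign $(I-A_i-A_j)^\sharp$ to the further user of the edge $ij$. Then $\sum_kS_k\approx I$ and $S_k^2\approx S_k$, so this is a splitting.

Conversely, in any splitting let $\hat u_i\hat u_i^T\otimes A_i$ be the covariance of the user with vector $u_i$. Lemma VIII.1(a) gives $A_i^2\approx A_i$ and $\tau(A_i)\to1/3$. For adjacent $i,j$ we have $\langle u_i,u_j\rangle=1$, so orthogonality of the two covariances gives $A_iA_j\approx0$. Lemma VIII.2(b) completes the proof. ∎

## IX. Conclusion

We have determined when the maximal-error and average-error sum capacities of a Gaussian vector MAC agree. The condition is undecidable, and the maximal-error sum capacity cannot be approximated to within any additive constant, even for four users.

Our channels use an unbounded number of receive antennas. The results leave open whether the sum capacity is computable for two or three users, or for a fixed number $d\ge2$ of receive antennas. They also do not determine the full maximal-error region of the scalar channel.

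## Appendix: Proofs of Lemmas VIII.1 and VIII.2

*Proof of Lemma VIII.1.* (a) We have $\tau(S_k)\le p_k$ and $\sum_k\tau(S_k)\to d=\sum_kp_k$. Hence $\tau(S_k)\to p_k$. Also
$$S_k-S_k^2\approx\sum_{l\ne k}S_kS_l,$$
so orthogonality implies $S_k^2\approx S_k$. Conversely, if $S_k^2\approx S_k$, taking traces gives
$$\sum_{l\ne k}\|S_k^{1/2}S_l^{1/2}\|_2^2\to0.$$
By boundedness, $S_kS_l\approx0$.

(b) Since $\tau(X^2)\to p$, we can take $X^\sharp=\min\{1,p/\tau(X^2)\}\,X^2$. ∎

*Proof of Lemma VIII.2.* (a) Regard each complex projection as a real projection of twice the size, which preserves normalized traces. With colors taken modulo 3, put
$$A_{(v,c)}=\Pi_{v,c}\oplus\Pi_{v,c+1}\oplus\Pi_{v,c+2}.$$
This has normalized trace $1/3$. Different colors at the same vertex give orthogonal projections. For the remaining edges of $F$, use $\|\Pi\Pi'\|_2^2=\tau(\Pi\Pi')$, which holds for any two orthogonal projections.

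(b) Let $X_v=I-\sum_cA_{(v,c)}$. Then $X_v^2\approx X_v$, so $\tau(X_v)=\|X_v\|_2^2+o(1)$. The graph $G$ has $m/3$ vertices, so $\sum_v\tau(X_v)\to0$. Hence $X_v\approx0$ for every $v$.

It remains to round to exact projections, which we do in the standard way [25]. For symmetric $X$, let $[X]$ be its spectral projection onto $[\frac12,\infty)$. The scalar inequality $|x-\mathbf 1_{x\ge1/2}|\le2|x^2-x|$ shows that $X^2\approx X$ implies $[X]\approx X$. Define
$$\Pi_{v,1}=[A_{(v,1)}],\qquad \Pi_{v,2}=\big[(I-\Pi_{v,1})A_{(v,2)}(I-\Pi_{v,1})\big],\qquad \Pi_{v,3}=I-\Pi_{v,1}-\Pi_{v,2}.$$
These are mutually orthogonal projections that sum to $I$, and $\Pi_{v,c}\approx A_{(v,c)}$. Thus $\tau(\Pi_{u,c}\Pi_{v,c})\to0$ on every edge $uv$ of $G$. ∎
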